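\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\title{Avrami's law from unbalanced Glauber dynamics\\ with Kac interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Kolmogorov--Johnson--Mehl--Avrami law from Glauber dynamics
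with a Kac interaction on the infinite lattice, in any dimension. The
dynamics is attractive and has one stable and one metastable phase. It need
not be reversible. We start it from the all-minus configuration and observe
it on a space-time scale which is exponentially large in the interaction
volume $\ga^{-d}$. In the limit, nuclei of the stable phase appear at the
points of a Poisson process and expand by Huygens' principle. For the Ising
model in a field below the spinodal value, the relaxation time is
$\exp((\beta\Gamma+o(1))\ga^{-d}/(d+1))$, where $\Gamma$ is the free energy
barrier.

The growth of the nuclei is controlled by sub and super solutions built from
a traveling wave. The main new step is a quantitative instability of
near-critical droplets, which needs no information on their shape and no
Gibbs structure.
\end{abstract}

\noindent Keywords: Metastability, Avrami's law, Huygens' principle, Kac
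potential.\\ 2020MSC: 60K35, 82C22, 82C26.

\section{Introduction}

This paper concerns the decay of a metastable phase in infinite volume. In
the theory of Kolmogorov \cite{Ko}, Johnson and Mehl \cite{JM} and Avrami
\cite{Av}, droplets of the stable phase are born at Poisson points of
space-time and then expand at constant speed. The untransformed fraction at
time $t$ is therefore $\exp(-Ct^{d+1})$. For spin dynamics this picture has
been tested by simulation \cite{RRN}, while the rigorous results
\cite{CM,DS,Sc,SS} concern the logarithm of the relaxation time. We prove the
picture itself for systems with a Kac interaction.

The starting point is the derivation of Huygens' principle from unbalanced
Glauber-Kawasaki dynamics by Funaki, van Meurs, Sethuraman and Tsunoda
\cite{FvMST}. Their sub and super solutions satisfy the differential
inequality with a strict margin, and this margin absorbs errors of
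microscopic origin. We use that idea over exponentially long times, on which
propagation competes with thermal nucleation.

\subsection{The Glauber dynamics with Kac interaction}

Let $d\ge1$, let $\ga>0$ be small and put $n=\ga^{-d}$. We fix a radial
function $J\in C^2(\R^d)$ with $\int J=1$ which is positive on the open unit
ball and zero elsewhere. A configuration $\si\in\{-1,1\}^{\ga\Z^d}$ has the
local magnetization
\[
 u[\si](x)=\frac1n\sum_{y\in\ga\Z^d}J(x-y)\si(y),\qquad x\in\R^d .
\]
The field acting on the site $y$ is $H_y(\si)=u[\si](y)-J(0)\si(y)/n$. Each
site carries a Poisson clock of rate one, and each ring carries an
independent mark, uniform on $[-1,1]$. At a ring at $y$, the spin $\si(y)$
becomes $+1$ if the mark is below $g(H_y(\si))$, and $-1$ otherwise. We assume
the following on $g\in C^2(\R;(-1,1))$.
\begin{itemize}
\item[(BS)] $g'>0$, and $g$ has exactly three fixed points $m_-<m_0<m_+$.
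Moreover $g'(m_0)>1$, and $g'<1$ outside $(m_-,m_+)$.
\item[(UB)] $\int_{m_-}^{m_+}(g(s)-s)\,ds>0$.
\end{itemize}
We denote the process by $\si_t$ and put $u_t=u[\si_t]$. All copies of the
process use the same clocks and marks, so that they preserve order.

The main example is the heat bath dynamics of the Ising model,
\begin{equation}\label{ising}
 g(s)=\tanh\beta(s+h),\qquad \beta>1,\quad 0<h<h_{\rm sp}(\beta),
\end{equation}
where the spinodal field $h_{\rm sp}$ is the value at which $m_-$ and $m_0$
merge. For other choices of $g$ the dynamics is in general irreversible.

\subsection{The limiting evolution: Poisson nuclei and Huygens' principle}

On bounded regions of space-time, $u_t$ is close to a solution of
\begin{equation}\tag{$P$}\label{P}
 \partial_tu=-u+J*g(u);
\end{equation}
cf.\ \cite{DOPT}. We write $S_t$ for the solution operator. Let $\bar J$ be
the one-dimensional marginal of $J$. By \cite{EM} (see also \cite{Ch}), under
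(BS) and (UB) there are a unique speed $c_*$ and a profile $U\in C^1(\R)$,
unique up to translation, such that
\begin{equation}\label{U}
 -c_*U'=-U+\bar J*g(U),\qquad U'<0,\qquad U(\mp\infty)=m_\pm .
\end{equation}
The speed has the sign of the integral in (UB), so $c_*>0$.

Let $\mathcal P$ be a Poisson process of unit intensity on
$[0,\infty)\times\R^d$. The Johnson--Mehl model is the random function
\[
 \chi_t(x)=\begin{cases}
 m_+&\text{if }|x-y|\le c_*(t-s)\text{ for some }(s,y)\in\mathcal P,\\
 m_-&\text{otherwise.}\end{cases}
\]

\subsection{Main results: Avrami's law and the relaxation time}

\begin{thm}[Avrami's law]\label{t:main}
Assume {\rm(BS)} and {\rm(UB)}, and let $\si_0\equiv-1$. There are scales
$R=R_\ga$ with
$0<\liminf\ga^d\log R_\ga\le\limsup\ga^d\log R_\ga<\infty$ such that, as
$\ga\to0$,
\[
 \big(u_{Rt_i}(Rx_i)\big)_{i=1}^k\longrightarrow
 \big(\chi_{t_i}(x_i)\big)_{i=1}^k\quad\text{in law}
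\]
for all $k\ge1$ and $(t_i,x_i)\in(0,\infty)\times\R^d$. In particular, with
$V_d$ the volume of the unit ball,
\[
 \lim_{\ga\to0}\EE\,\si_{Rt}(0)
 =m_+-(m_+-m_-)\exp\Big(-\frac{V_d\,c_*^d}{d+1}\,t^{d+1}\Big),\qquad t>0 .
\]
\end{thm}

In the case \eqref{ising} we also identify the exponent of $R$. Let
$\mathcal M$ be the set of profiles $m:\R^d\to[-1,1]$ with $m-m_-\in L^2$,
endowed with the $L^2$ distance. The excess free energy is the continuous
functional
\[
 \cF(m)=\int W(m)\,dx-\tfrac12\big\langle m-m_-,J*(m-m_-)\big\rangle ,
\]
where $\beta W(s)=I(s)-I(m_-)-I'(m_-)(s-m_-)$ and
$I(s)=\int_0^s\operatorname{artanh}$. Let $\cB\subset\mathcal M$ consist of
the profiles for which $S_t(J*m)\to m_-$ uniformly as $t\to\infty$. The
barrier is the least free energy on the boundary of this basin,
\[
 \Gamma=\inf_{m\in\partial\cB}\cF(m).
\]

\begin{thm}[Relaxation time]\label{t:ising}
In the case \eqref{ising}, $0<\Gamma<\infty$ and
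$\ga^d\log R_\ga\to\beta\Gamma/(d+1)$. Consequently, for $\si_0\equiv-1$ and
$t=\exp(\lambda\ga^{-d})$, the magnetization $\EE\,\si_t(0)$ tends to $m_-$ if
$0<\lambda<\beta\Gamma/(d+1)$, and to $m_+$ if $\lambda>\beta\Gamma/(d+1)$.
\end{thm}

\subsection{Structure of the proof of Theorem \ref{t:main}}

We first fix some constants. Take $a,\kappa\in(0,1)$ so small that $m_++a<1$
and
\begin{equation}\label{a}
 g'\le1-\kappa\quad\text{on }[-3,m_-+4a]\cup[m_+-4a,3].
\end{equation}
In the case \eqref{ising} we also require $W''>1$ on $[m_-,m_-+2a]$, which is
possible since $W''(m_-)=1/g'(m_-)$. Put
\[
 K=2e\max_{[-3,3]}g',\qquad v=2K+c_*+2,\qquad
 \ell=\ga\lceil\ga^{-1/2}\rceil .
\]
We write $B(x,r)$ for closed balls and $B_r=B(0,r)$. A function $u$, or a
configuration with local magnetization $u$, has a \emph{nucleus} centered at
$x$ if $u\ge m_+-a$ on $B(x,\rho_*)$. The radius $\rho_*$ is fixed in Lemma
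\ref{l:huy}.

The proof of Theorem \ref{t:main} rests on two theorems and on the
propagation estimates of Section \ref{s:prop}. The first theorem excludes
long-lived intermediate states.

\begin{thm}[Nucleation or loss of memory]\label{t:forget}
There is a scale $M=M_\ga\in\ell\Z$ with $n^3\le M=e^{o(n)}$ such that the
following holds for small $\ga$. Let $\si_t$ start from any configuration,
let $\om_t$ start from all minus, and let $x\in\ga\Z^d$. With probability at
least $1-e^{-\sqrt M}$, either $\si_M(x)=\om_M(x)$, or $\si_t$ has a nucleus
centered in $B(x,3vM)$ for some $t\le M$.
\end{thm}

Let $A=\lceil4v\rceil+2$ and $\Lambda=[-AM,AM)^d$. The \emph{box process} is
the dynamics with the spins outside $\Lambda$ frozen to $-1$. Let $p=p_\ga$ be
the probability that the box process, started from all minus, has a nucleus
at some time in $[0,2M]$.

\begin{thm}[Nucleation probability]\label{t:rate}
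There are $c,C>0$ such that $e^{-Cn}\le p\le e^{-cn}$ for small $\ga$. In the
case \eqref{ising}, $0<\Gamma<\infty$ and $n^{-1}\log p\to-\beta\Gamma$.
\end{thm}

By Theorem \ref{t:forget}, the process is determined by its recent marks
except near a nucleus. Nucleation is thus described by a finite-range
dependent field of rare events, which has a Poisson limit on a scale $R$ of
order $Mp^{-1/(d+1)}$. Since $M$ is subexponential, a front rarely meets a
large fluctuation in a cell of size $M$, and it keeps the speed $c_*$.

\subsection{Discussion}

The closest earlier work is that of Schonmann \cite{Sc} and of Schonmann and
Shlosman \cite{SS}. For the planar nearest-neighbor Ising model as $h\to0$,
\cite{SS} finds the exponent of the relaxation time, including the factor
$1/(d+1)$. Dehghanpour and Schonmann \cite{DS} and Cerf and Manzo \cite{CM}
find the exponent at fixed field and vanishing temperature. Theorem
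\ref{t:ising} is the counterpart for the Kac limit. Theorem \ref{t:main} is of
a finer kind, because it describes the transformation within the window in
which it takes place. We are not aware of an earlier derivation of the
Johnson--Mehl model from a metastable spin dynamics.

Sharp asymptotics for the first nucleation in large finite volumes at low
temperature are given in \cite{BHS}. For Kac potentials, the study of
metastability goes back to Penrose and Lebowitz \cite{PL}, and Comets
\cite{Co} treated nucleation on a torus comparable to the interaction range.
Neither setting involves the growth of many nuclei. In \cite{FvMST} the
interface is prescribed by the initial condition, and the time scale is too
short for nucleation.

Avrami's formula is not a formal consequence of nucleation and growth. In a
simplified model of the planar Ising dynamics at low temperature, droplets
fill the corners between them so fast that the relaxation time drops by a
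logarithmic factor \cite{BGMRS}. In our setting the super solution of Lemma
\ref{l:huy} rules out such cooperation. It uses that $J$ is radial.

Several tools are borrowed. The barriers follow \cite{FvMST} and go back to
Fife and McLeod \cite{FM}. The comparison with translates in Lemma
\ref{l:inst} is a version of the sliding method \cite{BN}. Restricted Gibbs
measures are used as in \cite{PL,Sc}. The new ingredients are the exponential
rate in Lemma \ref{l:inst} and its consequence, Theorem \ref{t:forget}.

We do not compute the subexponential factor of $R$, nor its exponent for
irreversible dynamics. The regime of fixed $\ga$ and vanishing $h$ is not
covered.

Section \ref{s:pde} treats equation \eqref{P}. Section \ref{s:spin} transfers
the results to the spin system and proves Theorem \ref{t:forget}. Theorem
\ref{t:rate} is proved in Section \ref{s:rate}, and the main theorems in
Section \ref{s:main}. Throughout, $\ga$ is small enough, and the constants
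$c,C$ depend neither on $\ga$ nor on the initial configuration. ``With high
probability'' means with probability tending to one as $\ga\to0$.

\section{Propagation and instability for \eqref{P}}\label{s:pde}

\subsection{Comparison estimates}

All solutions of \eqref{P} below take values in $[-3,3]$. Equation \eqref{P}
satisfies the comparison principle, and $S_t$ commutes with translations. Put
$L=1+2\|\nabla J\|_{L^1}$. The class
\[
 \cU=\{u:\ |u|\le2,\ \operatorname{Lip}u\le L\}
\]
is invariant under $S_t$ and contains every $u[\si]$. Gronwall's lemma in a
weighted norm gives
\begin{equation}\label{lip}
 |S_tu-S_tw|(x)\le e^{Kt}\sup_y e^{-|y-x|}|u-w|(y).
\end{equation}
In particular, if $\dot\alpha=g(\alpha)-\alpha$, then
\begin{equation}\label{ode}
 u\ge\alpha(0)\text{ on }B(x,r)\quad\Longrightarrow\quad
 S_tu(x)\ge\alpha(t)-6e^{Kt-r},
\end{equation}
and the analogous upper bound holds. If $u\ge w$, then $z=S_tu-S_tw$ satisfies
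$\partial_tz\ge-z+cJ*z$. Since $J^{*j}$ is positive on the open ball of radius
$j$, we get for $t,r>0$
\begin{equation}\label{pos}
 (S_tu-S_tw)(x)\ge c(t,r)\int_{B(x,r)}(u-w),\qquad c(t,r)>0 .
\end{equation}

\subsection{Propagation of the interface}

\begin{lem}\label{l:huy}
There is $\rho_*\ge1$ such that the following holds for every $\e\in(0,c_*)$,
all $t$ large enough depending on $\e$, and all $u\in\cU$.
\begin{enumerate}
\item If $u\ge m_+-a$ on $B_{\rho_*}$, then $S_tu\ge m_+-\e$ on
$B_{(c_*-\e)t}$.
\item If $u\le m_-+a$ on $B_{(c_*+\e)t}$, then $S_tu(0)\le m_-+\e$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\e'\in(0,c_*)$, $q\in(0,a)$ and $r>0$ put
$r_\pm(t)=r\mp(c_*\pm\e')t$ and
\[
 u^\pm(t,x)=U(\xi^\pm)\pm q,\qquad \xi^\pm=\pm\big(r_\pm(t)-|x|\big).
\]
For $|y|\le1$ we have $|x-y|=|x|-y\cdot x/|x|+O(1/|x|)$. We use this when
$|x|\ge r_\pm/2$. When $|x|<r_\pm/2$, the values of $U$ that enter are
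uniformly close to one of its limits. Hence \eqref{U} gives
\[
 \pm\big(\partial_tu^\pm+u^\pm-J*g(u^\pm)\big)
 =\e'|U'(\xi^\pm)|+q-\bar J*|g(U\pm q)-g(U)|(\xi^\pm)+o(1),
\]
where $o(1)\to0$ uniformly as $r_\pm(t)\to\infty$. By \eqref{a} there is $z_0$
such that the convolution is at most $(1-\kappa)q$ for $|\xi^\pm|\ge z_0$. For
$|\xi^\pm|\le z_0$ it is at most $Kq\le\e'\min_{[-z_0,z_0]}|U'|$, if $q$ is
small given $\e'$. The right-hand side is therefore at least $\kappa q+o(1)$.
So $u^-$ and $u^+$ are strict sub and super solutions as long as $r_\pm(t)$
exceeds some $r_q$.

Let $u\ge m_+-a$ on $B_\rho$. By \eqref{ode} there are $s_q$ and $C_q$ such
that $S_{s_q}u\ge m_--q/2$ everywhere and $S_{s_q}u\ge m_+-q$ on
$B_{\rho-C_q}$. Enlarging $C_q$, we also have $u^-(0,\cdot)\le m_--q/2$
outside $B_{r+C_q}$. Thus $S_{s_q}u\ge u^-(0,\cdot)$ with $r=r_q$, provided
that $\rho\ge r_q+2C_q$. By comparison,
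\[
 S_{s_q+t}u\ge m_+-2q\quad\text{on }B_{(c_*-\e')t-C}.
\]
We apply this first with $\e'=c_*/2$ and $2q\le a$, and let $\rho_*$ be the
resulting radius. Then a nucleus reaches any prescribed radius in bounded
time. A second application with $\e'=\e/2$ and $2q\le\e$ proves (1).

For (2) take $\e'=\e/2$ and $2q\le\e$. In the same way,
$S_{s_q}u\le u^+(0,\cdot)$ with $r=(c_*+\e)t-2C_q$. Up to time $t$ we have
$r_+\ge\e t/2-2C_q$. Hence $S_tu(0)\le u^+(t-s_q,0)\le m_-+2q$ for large $t$.
\end{proof}

\subsection{Instability of near-critical droplets}

For $\rho>0$ put $w^\rho(x)=\max_{|y|\le\rho}w(x+y)$. Given $\eta\in(0,a)$ and
$r\ge1$, we say that $w$ has a \emph{plateau} if $w\ge m_0-3\eta$ on some ball
of radius $r$. The next lemma shows that a solution which has not decayed is
exponentially close to one which forms a plateau.

\begin{lem}\label{l:inst}
There are an integer $T_0$ and $\theta_1>0$, depending on $\eta$ and $r$, such
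that the following holds for all large $k$. If $w\in\cU$ and
$\sup S_{kT_0}w>m_0-\eta$, then $S_t(w^{\rho_0})$ with
$\rho_0=e^{-\theta_1k}$ has a plateau for some $t\le kT_0$.
\end{lem}

\begin{proof}
Put $\bar\rho=\eta/(4L)$ and $\hat\rho=\rho\wedge\bar\rho$. We first find $T_0$
and $\theta\in(0,\eta]$ such that, for every $\rho>0$ and every $w\in\cU$
without a plateau,
\begin{equation}\label{step}
 S_{T_0}(w^\rho-q)\ge(S_{T_0}w)^\rho-q/2,\qquad q=\theta\hat\rho .
\end{equation}
Fix $x$ and $|y|\le\rho$, and put $\tilde w=w(\cdot+y)$. We must show that
$S_{T_0}(w^\rho-q)(x)\ge S_{T_0}\tilde w(x)-q/2$. We distinguish two cases,
using a large radius $r'$ chosen in the first one.

\emph{Case 1: $\tilde w\le m_0-2\eta$ on $B(x,r')$.} Let
$\dot\alpha=g(\alpha)-\alpha$ with $\alpha(0)=m_0-2\eta$, and let $b_0(t)$ be
the maximum of $g'$ on $[-3,\alpha(t)]$. Since $\alpha(t)\to m_-$, by
\eqref{a} we can fix $T_0$ with $\exp\int_0^{T_0}(b_0-1)\le1/4$. The function
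$z=(S_t\tilde w-S_t(\tilde w-q))/q$ solves
\[
 \partial_tz=-z+J*(bz),\qquad z(0,\cdot)=1,
\]
with $0\le b\le K$. By \eqref{ode}, $b\le b_0+o(1)$ on
$[0,T_0]\times B(x,r'/2)$ as $r'\to\infty$. We can thus fix $r'$, independent
of $w$ and $q$, such that $z(T_0,x)\le1/2$. As $w^\rho\ge\tilde w$, this case
is complete.

\emph{Case 2: $\tilde w(x_1)>m_0-2\eta$ for some $x_1\in B(x,r')$.} Let $\nu$
be a unit vector with $y=|y|\nu$. Since there is no plateau, some
$x_2\in B(x_1+2r\nu,r)$ has $\tilde w(x_2)<m_0-3\eta$. Write $x_2=x_1+s\nu'$
with $|\nu'|=1$. Then $s\le3r$ and $\nu\cdot\nu'\ge1/2$, so that
\[
 |y-\hat\rho\nu'|^2\le|y|^2-|y|\hat\rho+\hat\rho^2\le\rho^2 .
\]
Therefore $w^\rho\ge\tilde w(\cdot-\hat\rho\nu')$, in addition to
$w^\rho\ge\tilde w$. For $\zeta\perp\nu'$ with $|\zeta|\le\bar\rho$, the
function $f(t)=\tilde w(x_2+\zeta-t\nu')$ satisfies $f(s)-f(0)\ge\eta/2$.
Hence
\[
 \int_0^s\big(f(t+\hat\rho)-f(t)\big)dt
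 \ge\hat\rho\,\big(f(s)-f(0)-L\hat\rho\big)\ge\hat\rho\,\eta/4 .
\]
Integration over $\zeta$ shows that the integral of $w^\rho-\tilde w$ over
$B(x,r'+3r+1)$ is at least $c\hat\rho$. By \eqref{pos} and \eqref{lip},
\[
 S_{T_0}(w^\rho-q)(x)\ge S_{T_0}\tilde w(x)+c'\hat\rho-e^{KT_0}q .
\]
The choice $\theta=\eta\wedge c'e^{-KT_0}$ completes the proof of
\eqref{step}.

Now put $w_j=S_{jT_0}w$ and $v_j=S_{jT_0}(w^{\rho_0})\ge w_j$. Suppose that no
$v_j$ with $j\le k$ has a plateau. Then neither does $w_j$. Define
$\rho_{j+1}=\rho_j+\theta\hat\rho_j/(2L)$. Since $w_{j+1}\in\cU$,
\eqref{step} yields by induction
\[
 v_j\ge w_j^{\rho_j}-\theta\hat\rho_j,\qquad j\le k .
\]
Take $\theta_1=\frac12\log(1+\theta/(2L))$. Then $\rho_j$ reaches $\bar\rho$
within $k/2+1$ steps and grows linearly afterwards, so $\rho_k\ge r$ for
large $k$. Hence $v_k\ge m_0-2\eta$ on a ball of radius $r$, a contradiction.
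\end{proof}

A \emph{push} is a map $\Pi w=w+b(1-w)_+1_B$, where $b\in(0,1)$ and $B$ is a
ball of radius $r\ge1$. It preserves order. Its \emph{size} is $\sqrt b\,r^d$.

\begin{lem}\label{l:push}
For every $\e>0$ there are arbitrarily large integers $T$, each with a
constant $C_T$, such that the following holds. If $u\in\cU$ and
$S_Tu(x)\ge m_-+a/2$, then there are $s_1,s_2,s_3\in[0,C_T]$ and pushes
$\Pi_1,\Pi_2$ of total size at most $\e$ such that
\[
 S_{s_3}\Pi_2S_{s_2}\Pi_1S_{s_1}u\ge m_+-a/2
\]
on a ball of radius $\rho_*$. This ball and those of the pushes lie in
$B(x,C_T)$.
\end{lem}

\begin{proof}
Take $x=0$. We begin with the second push. For small $\eta$ let
$b_2=4\eta/(1-m_0)$. A push with this $b_2$ on a plateau raises it to at least
$m_0+\eta$. Since $g'(m_0)>1$, the ODE carries $m_0+\eta$ to $m_+-a/4$ in a
time $s_3=O(|\log\eta|)$. By \eqref{ode}, a plateau of radius $r=C|\log\eta|$
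thus leads to the required bound on a concentric ball of radius $\rho_*$. We
fix $\eta$ such that $\sqrt{b_2}\,r^d\le\e/2$, and use Lemma \ref{l:inst} with
these $\eta$ and $r$.

Fix integers $s_1$ and $s'$ such that $S_{s_1}2\le m_++a$ and
$S_{s'}(m_0-\eta)\le m_-+a/8$. For large $k$ put $T=s_1+kT_0+s'$ and
$D=(K+1)T$. We truncate $u_1=S_{s_1}u$ by
\[
 w=(-2)\vee\big(u_1\wedge(2-L\dist(\cdot,B_D))\big)\in\cU .
\]
Then $w\le u_1$, with equality on $B_D$. By \eqref{lip},
$S_{kT_0+s'}w(0)>m_-+a/4$, and hence $\sup S_{kT_0}w>m_0-\eta$. By Lemma
\ref{l:inst}, $S_{s_2}(w^{\rho_0})$ has a plateau for some $s_2\le kT_0$. As
$w^{\rho_0}=-2$ outside $B_{D+5}$, \eqref{ode} shows that the plateau is
centered in $B_{3D}$.

Let $\Pi_1$ be the push on $B_{D+5}$ with $b_1=L\rho_0/(1-m_+-a)$. Then
$\Pi_1u_1\ge w^{\rho_0}$, so $S_{s_2}\Pi_1u_1$ has the same plateau. The size
of $\Pi_1$ is at most $Ck^de^{-\theta_1k/2}$, which is below $\e/2$ for large
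$k$.
\end{proof}

\section{Estimates for the spin system}\label{s:spin}

\subsection{Comparison with \eqref{P} and between copies}

Given parameters $(T,\de,r)$, we call a point $(t,x)$ \emph{regular} if
$|u_{t+s}-S_su_t|\le\de$ on $B(x,r)$ for all $s\le T$.

\begin{lem}\label{l:lln}
For each $(T,\de,r)$ there is $c>0$ such that any $k$ given points of
$[0,\infty)\times\R^d$ at mutual distance at least $1$ are all irregular with
probability at most $e^{-cnk}$.
\end{lem}

\begin{proof}
For $z\in\R^d$ consider the martingale
\[
 N_s(z)=u_{t+s}(z)-u_t(z)-\int_t^{t+s}\frac1n\sum_yJ(z-y)
 \big(g(H_y(\si_\tau))-\si_\tau(y)\big)d\tau .
\]
Since $u_\tau\in\cU$, the integrand is $J*g(u_\tau)(z)-u_\tau(z)+O(\ga)$.
Gronwall's lemma gives
\[
 \sup_{s\le T}|u_{t+s}-S_su_t|(y)
 \le C\Big(\ga+\sup_{s\le T,\,z}e^{-|z-y|}|N_s(z)|\Big).
\]
For $s\le T$, $N_s$ is bounded and Lipschitz, with deterministic constants. So
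there is $\de'>0$ such that, if $(t,x)$ is irregular, then $|N_s(z)|>\de'$ for
some $s\le T$ and one of a bounded number of given points $z$ at bounded
distance from $x$.

The jumps of $N(z)$ are $O(1/n)$ and occur at rate $O(n)$. Thus
$\exp(\pm\vartheta nN_s(z)-C\vartheta^2ns)$ is a supermartingale for
$\vartheta\le1$. Among the $k$ points we select $\lceil k/C\rceil$ which are so
far apart that no ring affects the martingales of two of them. Fix a point
$z$ and a sign for each, and stop each supermartingale when $\pm N$ exceeds
$\de'$. The product is again a supermartingale. For small $\vartheta$,
Markov's inequality gives a factor $e^{-cn}$ per selected point. Summing over
the choices of $z$ and of signs concludes the proof.
\end{proof}

For large $T$ we have $m_--\de/2\le S_Tu\le m_++\de/2$ for all $u\in\cU$.
Hence for each $\de>0$ there are $T$ and $c$ such that
\begin{equation}\label{range}
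 \PP\big(u_t(x)\notin[m_--\de,m_++\de]\big)\le e^{-cn},\qquad t\ge T .
\end{equation}

\begin{lem}\label{l:couple}
There is $\kappa'>0$ such that the following holds for two copies
$\si_t,\si'_t$, in which some spins may be frozen, and for any site $x$.
\begin{enumerate}
\item If the copies agree on $B(x,r)$ at time $0$ and no spin in this ball is
frozen, then they disagree at $x$ before time $t$ with probability at most
$e^{Kt-r}$.
\item If $\si_0\ge\si_0'$ and the copies have the same frozen spins, then
\[
 \PP\big(\si_t(x)\ne\si'_t(x),\ u[\si_s]\le m_-+2a\text{ on }B(x,r)
 \text{ for all }s\le t\big)\le e^{-\kappa't}+e^{-\kappa'r}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
A ring at $y$ leaves a disagreement with probability
$\frac12|g(H_y(\si))-g(H_y(\si'))|$. For (1), let $f_s(y)$ be the probability
of a disagreement at $y$ before time $s$. In the ball, $f_0=0$ and
$\partial_sf(y)\le(\max g')\,n^{-1}\sum_zJ(y-z)f(z)$. We compare $f$ with
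$e^{Ks+|y-x|-r}$.

For (2), let $f_s(y)$ be the probability that the copies disagree at $y$ at
time $s$ and that the bound on $u[\si]$ holds up to time $s$. By \eqref{a},
\[
 \partial_sf(y)\le-f(y)+(1-\kappa)\frac1n\sum_zJ(y-z)f(z),\qquad y\in B(x,r).
\]
For small $\kappa'$, the function $e^{-\kappa's}+e^{\kappa'(|y-x|-r)}$ is a
super solution. It is at least $1$ at time $0$ and outside the ball.
\end{proof}

By (1), copies which agree on $B(x,vM)$ keep agreeing at $x$ for a time $2M$,
except with probability $e^{-M}$. We refer to this as \emph{finite speed}.

\subsection{Propagation of the interface of $u_t$}\label{s:prop}

\begin{lem}\label{l:persist}
For all $\e,\de>0$ there are an integer $T_1$, a constant $C_1$ and regularity
parameters with the following property. Suppose that $u_0\le m_-+a$ on
$B(x,r)$ and that all points of $\Z^{d+1}$ in $[0,t]\times B(x,r)$ are regular.
Then for $s\le t$, on the ball $B(x,r-(c_*+\e)s-C_1)$, we have
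$u_s\le m_-+2a$, and $u_s\le m_-+\de$ if $s\ge T_1$.
\end{lem}

\begin{proof}
We may assume $\de\le a$. By Lemma \ref{l:huy}(2) there is $T_1\ge\sqrt d/c_*$
such that $u\le m_-+a$ on $B(y,(c_*+\e)T_1)$ implies
$S_{T_1}u(y)\le m_-+\de/4$. Take the parameters $(T_1,\de/4,\sqrt d)$. By
induction, $u_{iT_1}\le m_-+\de/2$ on $B(x,r-(c_*+\e)iT_1)$ for
$1\le i\le t/T_1$. Between the times $iT_1$ we use \eqref{ode}, since constants
in $[m_-,m_0]$ are super solutions. This loses at most $\de/2$ in height and
$C_1$ in radius.
\end{proof}

If $r,t\le CM$ with $M=e^{o(n)}$, the regularity hypothesis fails with
probability at most $CM^{d+1}e^{-cn}$, which is exponentially small.

\begin{lem}\label{l:grow}
For $0<\e<a\wedge c_*$ there is $t_\e$ such that $u_t(x)\ge m_+-\e$ with high
probability. This is uniform over all $\si_0$ with a nucleus centered at some
$x_0$, all $t\ge t_\e$ and all $x\in B(x_0,(c_*-\e)t)$.
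\end{lem}

\begin{proof}
Let $T$ be large and write $t=2NT'$ with $T'\in[T,2T]$ and $N$ an integer. For
$i+j$ even and $|i|\le j\wedge(2N-j)$ put
\[
 x_{ij}=x_0+\frac j{2N}(x-x_0)+ie_1 .
\]
Call $(i,j)$ open if $(jT',x_{ij})$ is regular with parameters
$(2T,\e/2,2c_*T)$. Suppose that $(i,j)$ is open and that there is a nucleus
centered at $x_{ij}$ at time $jT'$. By Lemma \ref{l:huy}(1) with $\e/4$ in
place of $\e$, we then have $u_{(j+1)T'}\ge m_+-\e$ on both balls
$B(x_{i\pm1,j+1},\rho_*)$. So it suffices to find an open oriented path from
$(0,0)$ to $(0,2N)$.

We use the contour argument of \cite[Section 10]{Du}. If there is no such
path, a contour crosses the rhombus of indices from its left side to its
right side. At least half of its steps go to the right, and each of these
borders a closed site. A contour of length $l$ therefore requires $l/4$ closed
sites. It starts within distance $O(l)$ of a tip of the rhombus, so there are
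at most $Cl3^l$ such contours. By Lemma \ref{l:lln}, the total probability is
at most $\sum_{l\ge1}Cl3^le^{-cnl/4}\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:forget}}

We first realize the pushes by a change of measure.

\begin{lem}\label{l:cheap}
For every $\e>0$ there are arbitrarily large integers $T$ and constants $C_T$
such that the following holds. If $S_Tu_0(x)\ge m_-+a/2$, then with
probability at least $e^{-\e n}$ a nucleus centered in $B(x,C_T)$ appears
before time $C_T$.
\end{lem}

\begin{proof}
Apply Lemma \ref{l:push} with a small $\e'$. Let $b_i$ and $r_i$ be the
parameters of $\Pi_i$, and let $B_i^+$ be its ball with the radius increased
by $1$. Let $A_i$ contain each site of $B_i^+$ independently with probability
$b_i$. The process $Y$ follows the dynamics from $\si_0$, except that the
spins in $A_1$ are set to $+1$ at time $s_1$, and those in $A_2$ at time
$s_1+s_2$. By the law of large numbers, with high probability these
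operations raise $u[Y]$ at least as much as $\Pi_i$ does, up to $o(1)$. By
Lemma \ref{l:lln} and \eqref{lip}, with high probability
$u[Y]\ge m_+-3a/4$ on the final ball at time $s_1+s_2+s_3$.

The process $X$ starts from $\si_0$ and, at each ring, copies the new spin of
$Y$. It differs from $Y$ only on $A_1\cup A_2$, so with high probability
$u[X]\ge u[Y]-C(b_1+b_2)-o(1)$. As $b_i\le\e'^2$, the process $X$ has a nucleus
at the final time with probability at least $1/2$.

We record all rings together with the resulting spins. Given $A_1$ and $A_2$,
the outcome $\pm1$ at $y$ has intensity $(1\pm g(H_y(Y)))/2$ for $X$. For the
true dynamics it has intensity $(1\pm g(H_y(X)))/2$. These intensities are
bounded below and differ at finitely many sites. By Girsanov's formula and
convexity, the relative entropy of the law of $X$ with respect to the true
law satisfies
\[
 \mathrm{Ent}\le C\,\EE\int\sum_y|H_y(Y_s)-H_y(X_s)|\,ds
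 \le C\,\EE\big(|A_1|+|A_2|\big)\le C\e'n .
\]
Here we used that a disagreement lasts only until the next ring at its site.
The constant $C$ does not depend on $\e'$. By the entropy inequality, the true
probability of a nucleus is at least $\exp(-2\,\mathrm{Ent}-2\log2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:forget}]
Let $M$ be the least multiple of $\ell$ above $e^{\e n}$. It suffices to prove
the estimate for each small fixed $\e$, since we can then let $\e$ tend to $0$
slowly with $\ga$.

Call a time interval \emph{successful} if, at some time in it, $\si$ has a
nucleus centered in $B(x,3vM)$ or the two copies agree on $B(x,vM)$. We claim
that $[0,2n]$ is successful with probability at least $\frac14e^{-\e n/4}$, for
any ordered pair of initial configurations. By the Markov property, $[0,M]$
then fails to be successful with probability at most $\exp(-M^{2/3})$. The
theorem follows by finite speed.

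To prove the claim, take $T_1,C_1$ from Lemma \ref{l:persist} with $(1,a)$ in
place of $(\e,\de)$. Take $T\ge T_1$ from Lemma \ref{l:cheap} with $\e/4$ in
place of $\e$. Let $E$ be the event that $S_Tu_t(y)\ge m_-+a/2$ for some
integer $t\le n$ and some $y\in B(x,2vM)$. If $\PP(E)\ge1/2$, the claim follows
from Lemma \ref{l:cheap} and the strong Markov property. So it is enough to
show that on $E^c$, up to an event of probability $o(1)$, the copies agree on
$B(x,vM)$ at time $n$.

The regularity parameters of Lemma \ref{l:persist} do not depend on $\e$. For
small $\e$ we may therefore assume that all integer points of
$[0,n]\times B(x,2vM)$ are regular for that lemma. Fix an integer $j$, and
suppose that $E^c$ occurs and $u_{jT}(y_j)>m_-+a$ for some
$y_j\in B(x,\frac74vM)$. Lemma \ref{l:persist} provides points
$y_{j-1},\dots,y_0$ with
\[
 u_{iT}(y_i)>m_-+a,\qquad |y_{i+1}-y_i|\le(c_*+1)T+C_1 .
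\]
On $E^c$ we have $S_Tu_{iT}(y_{i+1})<m_-+a/2$. So for each $i<j$, the integer
point nearest to $(iT,y_{i+1})$ is irregular with parameters
$(T,a/2,\sqrt d)$. By Lemma \ref{l:lln}, such a chain exists with probability
at most $CM^dC^je^{-cnj}$. The constants depend on $T$, but the bound tends to
$0$ if $j$ is large.

We may thus assume $u_{jT}\le m_-+a$ on $B(x,\frac74vM)$. By Lemma
\ref{l:persist}, $u_t\le m_-+2a$ on $B(x,\frac32vM)$ for $jT\le t\le n$. By
Lemma \ref{l:couple}(2), the copies then agree on $B(x,vM)$ at time $n$ except
with probability $CnM^de^{-\kappa'n/2}$. This tends to $0$ for small $\e$.
\end{proof}

\section{Proof of Theorem \ref{t:rate}}\label{s:rate}

With probability at least $e^{-Cn}$, every site of $B_{\rho_*+1}$ rings during
$[0,1]$ and all its marks in that interval are below $g(-3)$. This creates a
nucleus, so $p\ge e^{-Cn}$. The box process lies below the unrestricted one,
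so Lemmas \ref{l:persist} and \ref{l:lln} give $p\le e^{-cn}$. In the rest of
this section we assume \eqref{ising}.

\subsection{The free energy}

A profile $m$ belongs to $\cB$ if and only if $\sup S_t(J*m)<m_0$ for some $t$.
By \eqref{lip}, $\cB$ is open. The convex set $\mathcal M$ contains both $m_-$
and profiles with a nucleus, which are not in $\cB$. Hence $\partial\cB$ is
nonempty and $\Gamma<\infty$.

The flow $\partial_tm_t=g(J*m_t)-m_t$ on $\mathcal M$ preserves order and
satisfies $J*m_t=S_t(J*m)$. Since $\operatorname{artanh}'\ge1$, for $t>0$
\begin{equation}\label{diss}
 \frac d{dt}\cF(m_t)
 =\frac1\beta\int\big(\operatorname{artanh}m_t
 -\operatorname{artanh}g(J*m_t)\big)\partial_tm_t
 \le-\frac1\beta\|\partial_tm_t\|_2^2 .
\end{equation}

Partition $\R^d$ into the \emph{blocks} $\ell(z+[0,1)^d)$, $z\in\Z^d$. Let
$\bar\si$ be the function whose value on each block is the average spin
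there. Then $|u[\si]-J*\bar\si|\le C\ell$. Let $\mu$ be the Gibbs measure in
$\Lambda$ with minus boundary condition. The box process is reversible for
$\mu$.

Let $Q\subset\Lambda$ be a union of blocks of bounded diameter. Fix the spins
$\zeta$ outside $Q$, and let $m,m'$ be two values of $\bar\si$ compatible with
$\zeta$. Let $\Delta(m,m')$ be the difference of their free energies, after
both are reset to $m_-$ at distance more than $1$ from $Q$. There are
$O(\sqrt n)$ blocks in $Q$, and replacing spins by block averages changes the
energy by $O(\ell n)$. Hence Stirling's formula gives, uniformly,
\begin{equation}\label{gibbs}
 \mu(\bar\si=m\mid\zeta)=\mu(\bar\si=m'\mid\zeta)\,
 e^{-\beta n\Delta(m,m')+o(n)} .
\end{equation}
The number of possible profiles in $Q$ is $e^{o(n)}$.

\subsection{The lower bound}

Fix $m^*\in\partial\cB$ and $\e>0$, and take $T$ from Lemma \ref{l:cheap}. We
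have $\sup S_T(J*m^*)\ge m_0$. So there are $m\in\cB$ and $x\in\R^d$ such that
$m-m_-$ has compact support, $\cF(m)\le\cF(m^*)+\e$ and
$S_T(J*m)(x)\ge m_-+a$. Choose $D$ large, with $m=m_-$ outside $B_D$, and then
$\de$ small. Let $Q$ be the union of the blocks which meet $B_{D+1}$. Among
the configurations of the box process define
\[
 \cS=\{\si:\ u[\si]\le m_-+\de\text{ on }\R^d,\
 |\bar\si-m_-|\le\de\text{ on }B_{D+5}\}.
\]
Let $\cA$ consist of the configurations which agree outside $Q$ with an
element of $\cS$, and whose block averages in $Q$ are those of $m$, rounded to
admissible values. By \eqref{gibbs} and the continuity of $\cF$,
\begin{equation}\label{AS}
 \mu(\cA)\ge\mu(\cS)\,e^{-\beta n(\cF(m^*)+3\e)} .
\end{equation}

For $\si\in\cA$ we have $|u[\si]-J*m|\le2\de$ on $B_{D+4}$, and
$u[\si]\le J*m+2\de$ everywhere. This has two consequences. First,
$S_Tu[\si](x)\ge m_-+a/2$ by \eqref{lip}. By Lemma \ref{l:cheap} and finite
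speed, the box process from $\si$ forms a nucleus in bounded time with
probability at least $\frac12e^{-\e n}$.

Second, since $m\in\cB$, there is $T'$ with $S_{T'}(J*m+2\de)\le m_-+a/2$. We
apply Lemmas \ref{l:lln} and \ref{l:persist} to the unrestricted process,
which dominates the box process. With high probability, $u_t\le m_-+2a$ within
distance $n$ of $\Lambda$ for $T'\le t\le n$. By Lemma \ref{l:couple}(2), the
box processes from $\si$ and from all minus coincide at time $n$ with high
probability.

The box process from all minus is in $\cS$ at time $n$ with high probability.
Indeed, Lemma \ref{l:persist} gives the first condition. For the second, fix
$T''$ with $e^{-T''}\le\de/8$. Lemmas \ref{l:lln} and \ref{l:persist} and finite
speed give $|u_t-m_-|\le\de/4$ on $B_{D+6}$ for $t\in[n-T'',n]$, with high
probability. A site there which rings in this interval has a final spin
between the two values obtained from its last mark with the thresholds
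$g(m_-\pm\de/2)$. These values are independent over the sites, and each block
has at least $\sqrt n$ sites. Hoeffding's inequality gives the second
condition.

Let $\pi$ and $\pi'$ be the laws at time $n$ of the box process started from
all minus and from $\mu(\cdot\mid\cA)$. We have shown that
$\sum_{\zeta\in\cS}\pi(\zeta)\wedge\pi'(\zeta)\ge1/2$. By reversibility and the
Cauchy--Schwarz inequality, the process from all minus is in $\cA$ at time
$2n$ with probability
\[
 \mu(\cA)\sum_\zeta\frac{\pi(\zeta)\pi'(\zeta)}{\mu(\zeta)}
 \ge\frac{\mu(\cA)}{4\mu(\cS)} .
\]
Together with \eqref{AS} and the first consequence, this yields
$\liminf n^{-1}\log p\ge-\beta\cF(m^*)$ for every $m^*\in\partial\cB$. Thus
$\liminf n^{-1}\log p\ge-\beta\Gamma$. As $p\le e^{-cn}$, also $\Gamma>0$.

\subsection{The upper bound}

\begin{lem}\label{l:energy}
For every $\e>0$ there are arbitrarily large $T$ and constants $c_T>0$ such
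that $\Psi(m)=\sup S_T(J*m)$ has the following properties.
\begin{enumerate}
\item If $m\in\cB$ and $\Psi(m)>m_-+a/2$, then $\cF(m)\ge\Gamma-\e$.
\item If $m\in\mathcal M$, $m\ge m_-$ and $\Psi(m)\le m_-+a$, then
$\cF(m)\ge c_T\|m-m_-\|_2^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{l:push} to $J*m$ with a small $\e'$. We follow the flow
from $m$, and replace each push by the path
$m\mapsto m+b(1-m)1_{B_i^+}$, $0\le b\le b_i$, with $B_i^+$ as in Lemma
\ref{l:cheap}. This raises $J*m$ at least as much as $\Pi_i$ does. We obtain a
continuous path in $\mathcal M$ from $m$ to a profile with a nucleus, and this
path crosses $\partial\cB$. The flow does not increase $\cF$. Since $W$ is
H\"older continuous of order $1/2$, the pushes increase $\cF$ by at most
$C\e'$.

(2) For $t\ge T$ we have $J*m_t\le m_-+a$. So $m_-\le m_{T'}\le m_-+2a$ at
$T'=T+\log(2/a)$. As $W''>1$ on this range and $\|J*f\|_2\le\|f\|_2$, we get
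$\cF(m_{T'})\ge c\|m_{T'}-m_-\|_2^2$. By \eqref{diss},
\[
 \|m-m_-\|_2^2\le2\|m_{T'}-m_-\|_2^2+2T'\int_0^{T'}\|\partial_tm_t\|_2^2\,dt
 \le C\cF(m).\qedhere
\]
\end{proof}

Fix $\e\in(0,\Gamma/2)$ and a large $T$ as in the lemma. The set
\[
 \cR=\{\si:\ \Psi(\bar\si\vee m_-)\le m_-+a\}
\]
is decreasing and contains the all-minus configuration. By Lemma
\ref{l:huy}(1) it contains no configuration with a nucleus. Let $\partial\cR$
be the set of its elements from which one flip leads out of $\cR$.

If the box process from all minus leaves $\cR$, so does the one started from
$\mu(\cdot\mid\cR)$. Until it leaves, the latter coincides with the process in
which flips out of $\cR$ are suppressed. That process is stationary, so
\begin{equation}\label{exit}
 p\le CnM^{d+1}\mu(\partial\cR\mid\cR).
\end{equation}

Let $\si\in\partial\cR$ and put $f=(\bar\si-m_-)_+$. One flip changes $J*f$ by
$O(1/n)$. Hence $S_T(m_-+J*f)\ge m_-+3a/4$ at a point within distance $\sqrt d$
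of some $z\in\Z^d$. By \eqref{lip}, $z$ is at bounded distance from $\Lambda$,
so it takes $O(M^d)$ values. Let $Q_r$ be the union of the blocks in $\Lambda$
which meet $B(z,r)$, and put
\[
 m^r=m_-+f1_{Q_r},\qquad E(r)=\int_{Q_r}f^2 .
\]
Take $\e'$ small given $c_T$, and then $D$ large. For $r\in[D/2,D]$,
monotonicity and \eqref{lip} give $m_-+a/2<\Psi(m^r)\le m_-+a$. So $m^r\in\cB$,
and by Lemma \ref{l:energy},
\[
 \cF(m^r)\ge\Gamma-\e,\qquad \cF(m^r)\ge c_TE(r).
\]
Since $E(D+2)\le CD^d$, the function $1+E$ cannot grow geometrically on
$[D/2,D]$. Thus there is $r$ in this interval with
\[
 E(r+2)-E(r-2)\le\e'(1+E(r-2)).
\]

Let $m'=\bar\si-f1_{Q_r}$. Since $m'-m_-\le f1_{Q_r^c}$ and $J$ has range $1$,
\begin{align*}
 \Delta(\bar\si,m')
 &=\cF(m^r)-\big\langle f1_{Q_r},J*(m'-m_-)\big\rangle
 \ge\cF(m^r)-\big(E(r+2)-E(r-2)\big)\\
 &\ge(1-\e'/c_T)\cF(m^r)-\e'\ge\Gamma-2\e .
\end{align*}
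Rounding $m'$ down to admissible values changes this by $o(1)$. The rounded
profile is below $\bar\si$, so all configurations with that profile belong to
$\cR$. We condition on the spins outside $Q_{D+2}$, apply \eqref{gibbs}, and
sum over the profiles in $Q_{D+2}$ and over $z$. This gives
$\mu(\partial\cR\mid\cR)\le e^{-\beta n(\Gamma-2\e)+o(n)}$. By \eqref{exit},
the proof of Theorem \ref{t:rate} is complete. \hfill\qed

\section{Proof of Theorems \ref{t:main} and \ref{t:ising}}\label{s:main}

\subsection{The Poisson process of nuclei}

Extend the clocks to negative times. For $k\in\Z$, let $\om^k$ be the process
started from all minus at time $kM$, so that $\om^0=\si$. For $z\in\Z^d$, let
$\om^{k,z}$ be the corresponding box process in $zM+\Lambda$. We call
$(k,z)\in\Z^{d+1}$ a \emph{seed} if $\om^{k,z}$ has a nucleus at some time in
$[kM,(k+2)M]$. The seeds form a stationary field of density $p$. Its
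restrictions to two sets at $\ell^\infty$ distance at least $2A$ are
independent.

A seed is a \emph{leader} if there is no lexicographically smaller seed within
$\ell^\infty$ distance $2A$. Let $p^*$ be the density of leaders. Given a seed
$w$, consider the smallest seed within distance $2A$ of $w$. Either it is a
leader, or there is a seed at a distance in $(2A,4A]$ from $w$. Consequently
\begin{equation}\label{leader}
 \PP(w\text{ is a seed with no leader within distance }2A)\le Cp^2 ,
\end{equation}
and $p^*\le p\le Cp^*$. We define
\begin{equation}\label{R}
 R=M(p^*)^{-1/(d+1)} .
\end{equation}
By Theorem \ref{t:rate}, $R$ has the asymptotics stated in Theorems
\ref{t:main} and \ref{t:ising}, and $M/R\to0$.

The leaders also have a bounded range of dependence. Two leaders are more than
$2A$ apart, so two given indices are both leaders with probability at most
$p^2$. By the Chen--Stein bound \cite[Theorem 2]{AGG}, in a region of
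$O((R/M)^{d+1})$ indices the leaders are within total variation distance
$C(R/M)^{d+1}p^2=O(p)$ of a Poisson process. Therefore
\[
 \mathcal P_\ga=\{Mw/R:\ w\text{ is a leader}\}
\]
converges to a Poisson process of unit intensity on $\R^{d+1}$.

Fix $t>0$, $x\in\R^d$ and a small $\e>0$. Define
\begin{align*}
 \cC&=\{(s,y):\ 0\le s\le t,\ |y-x|\le c_*(t-s)\},\\
 \cC^-&=\{(s,y):\ \e\le s\le t-\e,\ |y-x|\le(c_*-2\e)(t-s)\},
\end{align*}
and let $\cC^+$ be the $C\e$-neighborhood of $\cC$, with $C$ large depending on
$t$. We show that with high probability
\begin{align}
 \mathcal P_\ga\cap\cC^-\ne\emptyset&\quad\Longrightarrow\quad
 u_{Rt}(Rx)\ge m_+-\e,\label{low}\\
 \mathcal P_\ga\cap\cC^+=\emptyset&\quad\Longrightarrow\quad
 u_{Rt}(Rx)\le m_-+\e.\label{up}
\end{align}

\subsection{Proof of \eqref{low}}

Let $w=(k,z)$ satisfy $Mw/R\in\cC^-$. If $w$ is a seed, let $\tau$ be the first
time at which $\om^{k,z}$ has a nucleus. Since $\si\ge\om^{k,z}$, the
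configuration $\si_\tau$ has the same nucleus. Its space-time position is
within $O(M)$ of $Mw$. By the strong Markov property and Lemma \ref{l:grow},
\[
 \PP\big(w\text{ is a seed},\ u_{Rt}(Rx)<m_+-\e\big)=o(p),
\]
uniformly in $w$. There are $O(1/p)$ such indices, which proves \eqref{low}.

\subsection{Proof of \eqref{up}}

Put $k_*=\lfloor Rt/M\rfloor$. For a site $y$, let $z(y)\in\Z^d$ be defined by
$y\in M(z(y)+[0,1)^d)$. We follow the sets
\[
 \cD_k=\{y:\ \si_{kM}(y)\ne\om^{k-1}_{kM}(y)\},\qquad k\ge1,
\]
noting that $\cD_1=\emptyset$. Call the cell $(k,z)$ \emph{smooth} if both of
the following hold:
\begin{itemize}
\item $u[\om^{k-1}_{kM}]\le m_-+a$ on $zM+\Lambda$;
\item the points $(kM+i,z')$ with $i\in\Z\cap[0,M]$ and
$z'\in\Z^d\cap(zM+\Lambda)$ are regular for $\si$, with the parameters that
Lemma \ref{l:persist} gives for $(\e,a)$.
\end{itemize}
Otherwise call it \emph{rough}.

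With high probability, the following two statements hold for all
$1\le k<k_*$ and all $y\in\cD_{k+1}\cap B(Rx,(t+3)vR)$.
\begin{itemize}
\item[(a)] Either $(k-1,z(y))$ is a seed, or $\dist(y,\cD_k)\le vM$.
\item[(b)] If $(k,z(y))$ is smooth, then $\dist(y,\cD_k)\le(c_*+3\e)M$.
\end{itemize}
There are $e^{O(n)}$ pairs $(k,y)$, and $M\ge n^3$. It thus suffices to prove
each statement for a given pair up to an event of probability
$Ce^{-\sqrt M}$.

For (a), suppose that $\dist(y,\cD_k)>vM$. By finite speed, $\si$ and
$\om^{k-1}$ agree at $y$ at time $(k+1)M$. Since $y\in\cD_{k+1}$, the processes
$\om^{k-1}$ and $\om^k$ disagree there. We apply Theorem \ref{t:forget} from
time $kM$. It shows that $\om^{k-1}$ has a nucleus centered in $B(y,3vM)$
before time $(k+1)M$. By finite speed and the choice of $A$, so does
$\om^{k-1,z(y)}$.

For (b), suppose that the cell is smooth and that the distance is larger. Then
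$u_{kM}\le m_-+a$ on $B(y,(c_*+3\e)M-1)$. By Lemma \ref{l:persist},
$u_s\le m_-+2a$ on $B(y,\e M)$ for $s\in[kM,(k+1)M]$. By Lemma
\ref{l:couple}(2) applied to $\si$ and $\om^k$, this is compatible with
$y\in\cD_{k+1}$ only on an event of probability at most $2e^{-\kappa'\e M}$.

Next we bound the number of rough cells along paths. Whether $(k,z)$ is rough
is determined by time $(k+2)M$. By Lemmas \ref{l:lln} and \ref{l:persist}, its
probability given the history up to time $(k-1)M$ is at most
$q=CM^{d+1}e^{-cn}$, and $q\to0$. So $j$ cells with distinct values of $k$ are
all rough with probability at most $q^{j/3}$. Consider the sequences
$(z_k)_{1\le k<k_*}$ with steps of length at most $v+\sqrt d$ and with
$|z_{k_*-1}-Rx/M|\le2v+\sqrt d$. There are at most $C^{k_*}$ of them. Hence,
except with probability $(2C)^{k_*}q^{\e k_*/3}\to0$, each of them has at most
$\e k_*$ rough cells $(k,z_k)$.

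Assume that all these events occur, and suppose that there is
$y_{k_*}\in\cD_{k_*}\cap B(Rx,2vM)$. As long as $(k-1,z(y_{k+1}))$ is not a
seed, let $y_k$ be a point of $\cD_k$ nearest to $y_{k+1}$. Since $\cD_1$ is
empty, (a) shows that we meet a seed for some $k\ge1$. By (a), (b) and the
bound on rough cells,
\[
 |y_{k+1}-Rx|\le(c_*+3\e)(k_*-k)M+\e k_*vM+2vM .
\]
By \eqref{leader}, with high probability every seed in the region considered
has a leader within distance $2A$. The leader of the seed we found gives a
point of $\mathcal P_\ga\cap\cC^+$.

Thus $\mathcal P_\ga\cap\cC^+=\emptyset$ implies, with high probability, that
$\cD_{k_*}$ does not meet $B(Rx,2vM)$. By finite speed,
$u_{Rt}(Rx)=u[\om^{k_*-1}_{Rt}](Rx)$ in that case. The process $\om^{k_*-1}$ has
run for a time between $M$ and $2M$. By Lemma \ref{l:persist} the right-hand
side is at most $m_-+\e$ with high probability. This proves \eqref{up}.

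\subsection{Conclusion}

The set $\cC^+\setminus\cC^-$ has volume $O(\e)$. We combine \eqref{low},
\eqref{up} and \eqref{range}, and let $\e\to0$. It follows that
\[
 u_{Rt}(Rx)-m_--(m_+-m_-)1_{\{\mathcal P_\ga\cap\cC\ne\emptyset\}}
 \longrightarrow0\quad\text{in probability}.
\]
This holds for each $(t_i,x_i)$ with the same $\mathcal P_\ga$, so the
convergence of $\mathcal P_\ga$ gives the joint convergence in Theorem
\ref{t:main}. By translation invariance,
$\EE\,u_s(0)=(1+O(\ga))\,\EE\,\si_s(0)$. The cone $\cC$ has volume
$V_dc_*^dt^{d+1}/(d+1)$, and Avrami's formula follows.

The exponent in Theorem \ref{t:ising} is given by \eqref{R} and Theorem
\ref{t:rate}. Since the process is attractive and starts from all minus,
$\EE\,\si_s(0)$ is nondecreasing in $s$. The last assertion of Theorem
\ref{t:ising} then follows from \eqref{range} and from Avrami's formula, on
letting $t\to0$ and $t\to\infty$. \hfill\qed

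\end{document}
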